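\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\T}{\mathbf T}
\newcommand{\Sw}{\mathcal S_\omega}
\newcommand{\Pb}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\Lv}{\mathcal L}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Rh}{\widehat R}
\newcommand{\Qt}{\widetilde Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Cauchy-Szeg\H o projection]{The Cauchy-Szeg\H o projection for pseudoconvex domains of class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
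\begin{abstract}
Let $D\subset\C^n$ be a bounded pseudoconvex domain whose boundary is of class $C^1$ and satisfies a doubling condition. We show that its Cauchy-Szeg\H o projection is bounded on $L^p(bD)$ for $1<p<\infty$. The condition holds for strongly pseudoconvex domains, in a sense that requires no second derivatives, and for domains of type $k$ in $\C^2$ with boundary of class $C^k$. The theorem fails for Lipschitz boundaries.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the smoothness that a domain $D\subset\C^n$, $n\ge2$, needs for its Cauchy-Szeg\H o projection to be bounded on $L^p$ for all $1<p<\infty$. Lanzani and Stein \cite{LS2} proved that two continuous derivatives suffice when $D$ is strongly pseudoconvex. We show that one suffices, as it does in the plane. At the same time we replace strong pseudoconvexity by a condition that allows the Levi form to vanish or to be unbounded.

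\subsection{Background}
Let $\sigma$ be surface measure on $bD$, and let $\omega$ be a positive continuous function on $bD$. Write $A(D)$ for the holomorphic functions on $D$ that are continuous on $\overline D$, and $\mathcal H^2$ for the closure of their boundary values in $L^2(bD)$. The Cauchy-Szeg\H o projection $\Sw$ is the orthogonal projection of $L^2(bD,\omega\,d\sigma)$ onto $\mathcal H^2$.
\smallskip

$\bullet$ When $n=1$, the projection $\mathcal S_1$ is bounded for all $1<p<\infty$ if $bD$ is of class $C^1$. For Lipschitz domains the range is in general smaller; see \cite{LS1}.
\smallskip

$\bullet$ When $n\geq2$ and $bD$ is smooth, the full range is known for strongly pseudoconvex domains \cite{PS}, \cite{KS}, for domains of finite type in $\C^2$ \cite{NRSW}, and for several classes of finite type in higher dimension \cite{MS}, \cite{Ko}, \cite{CD}. Unbounded models in $\C^2$ are treated in \cite{Pe}. Pseudoconvexity alone is not enough: see \cite{MZ} for piecewise smooth examples, and the announcement \cite{LS3} for the worm domains.
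\smallskip

$\bullet$ For boundaries of limited smoothness the closest result is the $C^2$ theorem of \cite{LS2}. It was extended to Muckenhoupt weights in \cite{WW} and \cite{DLLW}, and a weak-type estimate for the class $C^3$ is in \cite{SW}. These papers keep strong pseudoconvexity and at least two derivatives. They rest on Cauchy-Fantappi\`e kernels built from the Levi polynomial, which are not available here.

\subsection{Main results}
We measure the curvature of $bD$ by how closely complex hypersurfaces and complex curves can follow it, in analogy with the $\beta$-numbers of Jones \cite{Jo}.

Let $K\ge2$ and $0<\eps\le1$. Write $z=(z',z_n)$, and let $B(\zeta,r)$ denote a Euclidean ball in $\C^{n-1}$. By a \emph{chart} we mean a $K$-bi-Lipschitz biholomorphism from a neighborhood of a boundary point onto an open set $\mathcal U\subset\C^n$, under which $D$ corresponds to $\{\rho>0\}$. Here
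\[
\rho(z)=\Im z_n-\varphi(z',\Re z_n),
\]
and $\varphi:\R^{2n-1}\to\R$ has Lipschitz constant at most $\eps$. Put $M=\{\rho=0\}$. A holomorphic function $h$, defined on a ball or on a complex affine disc in $\C^{n-1}$, is \emph{$s$-flat} if $|\rho(z',h(z'))|\le s$ there. For $x\in M$ let
\[
\beta(x,r)=\inf\{s:\ \text{some $h$ with $h(x')=x_n$ is $s$-flat on }B(x',r)\}.
\]
Define $\beta_*(x,r)$ in the same way, with the ball replaced by an arbitrary affine disc of center $x'$ and radius $r$. We speak of a \emph{$(K,\eps)$-chart} if, for some $r_0>0$, we have $\inf_{M\cap\,\mathcal U}\beta(x,r_0)>0$ and
\begin{equation}\label{E:doub}
K^{-1}\lambda^{K}\beta(x,r)\le\beta_*(x,\lambda r)\le\beta(x,\lambda r)\le K\lambda^{1/K}\beta(x,r)
\end{equation}
for $x\in M\cap\mathcal U$, $0<r\le r_0$ and $0<\lambda\le1$. We say that $D$ satisfies the \emph{doubling condition} if $bD$ is covered by $(K,1)$-charts for some $K$.

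When $n=2$ we have $\beta_*=\beta$, so \eqref{E:doub} only asks that $\beta$ grow at a rate between two powers. If moreover $\varphi$ depends only on $z_1$, it holds whenever $\Delta\varphi$ is a doubling measure, which is the condition of Christ \cite{Ch}. In any dimension we call a pseudoconvex domain \emph{strongly pseudoconvex} if the charts can be chosen with $\beta\approx\beta_*\approx r^2$.

\begin{Thm}[Main Theorem]\label{T:main}
Let $D\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with boundary of class $C^1$ that satisfies the doubling condition. Then $\Sw$ extends to a bounded operator on $L^p(bD)$ for every $1<p<\infty$ and every positive continuous $\omega$.
\end{Thm}

\begin{Cor}\label{C:main}
The conclusion holds for the following bounded pseudoconvex domains.
\begin{itemize}
\item[(a)] Strongly pseudoconvex domains of class $C^1$ in $\C^n$. These include the domains with a strictly plurisubharmonic defining function of class $C^2$, or $C^{1,1}$.
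\item[(b)] Domains in $\C^2$ of class $C^k$ and of type at most $k$, for any $k\ge2$.
\end{itemize}
\end{Cor}

Part (a) contains the theorem of \cite{LS2}. Part (b) gives the $L^p$ estimate of \cite{NRSW} with only as many derivatives as occur in the definition of the type. We deduce Theorem \ref{T:main} from a quantitative statement.

\begin{Thm}\label{T:lip}
Given $n$, $K$ and $1<p<\infty$, there is an $\eps>0$ with the following property. If $D\subset\C^n$ is a bounded pseudoconvex domain whose boundary is covered by $(K,\eps)$-charts, then every $\Sw$ is bounded on $L^p(bD)$.
\end{Thm}

The last theorem shows that Corollary \ref{C:main}(a) involves no hidden smoothness, and that $C^1$ cannot be weakened to Lipschitz.

\begin{Thm}\label{T:sharp}
Let $n\ge2$.
\begin{itemize}
\item[(a)] Every bounded simply connected planar domain of class $C^1$ is the intersection of a bounded strongly pseudoconvex domain of class $C^1$ in $\C^n$ with a complex line transversal to its boundary.
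\item[(b)] There is a $K$ such that, for every $\eps>0$, some bounded strongly pseudoconvex domain in $\C^n$ is covered by $(K,\eps)$-charts and has $\mathcal S_1$ unbounded on $L^p$ for some $1<p<\infty$.
\end{itemize}
\end{Thm}

\noindent{\bf Remark A.} For $n\ge3$, condition \eqref{E:doub} requires all complex tangential directions to be comparable. So Theorem \ref{T:main} does not contain the results of \cite{MS} and \cite{CD}. We prove no weighted or endpoint estimates, and we do not treat large Lipschitz constants.
\smallskip

The proof of Theorem \ref{T:lip} has four steps.
\smallskip

\emph{Step 1: Geometry.} A subordination argument shows that two flat hypersurfaces which are close at one point stay close. This gives a family of boundary balls and a Whitney decomposition of $D$.
\smallskip

\emph{Step 2: Plurisubharmonic functions.} For large $a$ we find a function that differs from $-a\log\rho$ by an amount bounded independently of $a$, and whose Hessian is large on every Whitney cell. Such functions play the role they have in Catlin's work \cite{Ca}. The smoothing at a variable scale is related to that in \cite{Ch} and \cite{MMO}.
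\smallskip

\emph{Step 3: A Bergman projection.} For large $m$, the Bergman projection with weight $\rho^{2m-1}$ is bounded in $L^2$ with respect to any further weight that varies boundedly on the cells. The argument is that of Donnelly-Fefferman \cite{DF} and Berndtsson-Charpentier \cite{BC}. It follows that this projection preserves the $L^p$ norms of square functions.
\smallskip

\emph{Step 4: Passage to the boundary.} On each vertical complex line, the Hardy inner product of two functions is nearly the weighted Bergman inner product of their $m$-th derivatives. This yields an approximation to $\Sw$ whose error is a small term plus a smoothing term. From there we conclude as in \cite{LS2}. The idea of reaching the Szeg\H o projection through the Bergman projection goes back, for smooth domains, to \cite{NRSW} and \cite{MS}.

\subsection{Organization of the paper}
Part I contains Steps 1 to 3, in Sections \ref{S:geo} to \ref{S:berg}. In Part II, Section \ref{S:proof} proves Theorems \ref{T:main} and \ref{T:lip}, and Section \ref{S:ex} proves Corollary \ref{C:main} and Theorem \ref{T:sharp}.

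\section*{Part I: A weighted Bergman projection}

We fix a $(K,\eps)$-chart of a pseudoconvex domain, with the origin at a point of $M\cap\mathcal U$, and put $\eta=1/K$. All points will be near the origin, and all radii and heights will be small. How near and how small may depend on the chart, locally uniformly in the choice of origin. By contrast, the constants $c$, $C$ and those implied by $\lesssim$, $\approx$, $O(\cdot)$ depend only on $n$ and $K$, unless we say otherwise.

We also write $z=(x,y)$, where $x=(z',\Re z_n)$ and $y=\rho(z)$, and we identify $x$ with the point $z-iye_n$ of $M$. Lebesgue measure is $dx\,dy$. For $v\in\C$,
\begin{equation}\label{E:shift}
|\rho(z+ve_n)-\rho(z)-\Im v|\le\eps|\Re v| .
\end{equation}

\section{Geometry of the boundary}\label{S:geo}

\subsection{Flat functions}
\begin{Lem}\label{L:flat}
Let $h$ be $s$-flat on a ball $B$ of radius $r$, and let $B'$ be the concentric ball of radius $3r/4$.
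\begin{itemize}
\item[(a)] $|\nabla h|\lesssim1+s/r$ on $B'$.
\item[(b)] If $\tilde h$ is $s$-flat on $B$ and $|h-\tilde h|\le s$ at one point of $B'$, then $|h-\tilde h|+r|\nabla(h-\tilde h)|\lesssim s$ on $B'$.
\item[(c)] The function $q=-\rho(\cdot,h(\cdot))$ satisfies $|q(\zeta)-q(\tilde\zeta)|\lesssim s\,(|\zeta-\tilde\zeta|/r)^\eta$ on $B'$.
\end{itemize}
Parts (a) and (b) hold on discs as well, and do not use \eqref{E:doub}.
\end{Lem}
\begin{proof}
Suppose $f$ is holomorphic on $B$, vanishes at a point of $B'$, and satisfies $|\Im f|<A+|\Re f|$. Then $f/A$ omits the rays $\{it:t\in\R,\ |t|\ge1\}$. Hence $f=2Ag/(1-g^2)$, where $g$ maps $B$ into the unit disc and vanishes at the same point. The Schwarz-Pick lemma and Cauchy's estimate give $|f|+r|\nabla f|\lesssim A$ on $B'$. After subtracting a constant, this applies to $h$ with $A\approx r+s$ and to $h-\tilde h$ with $A\approx s$. This proves (a) and (b).

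For (c), the graph of $h_0=h+iq(\zeta)$ passes through a point $x\in M$ with $x'=\zeta$, and $h_0$ is $2s$-flat on $B(\zeta,r/4)$. By \eqref{E:doub} there are $h_j$, $j\geq1$, with $h_j(\zeta)=x_n$ that are $C2^{-j\eta}s$-flat on $B(\zeta,2^{-j}r/4)$. Suppose $2^{-J-1}r/16<|\tilde\zeta-\zeta|\le2^{-J}r/16$ with $J\ge0$; otherwise there is nothing to prove. By (b),
\[
|h_j-h_{j+1}|(\tilde\zeta)\lesssim2^{-j\eta}2^{j-J}s\qquad(j<J).
\]
Summing, we get $|q(\zeta)-q(\tilde\zeta)|=|\rho(\tilde\zeta,h_0(\tilde\zeta))|\lesssim2^{-J\eta}s$.
\end{proof}

\subsection{Boundary balls}
Let $\tau(x,s)=\sup\{r\le r_0:\beta(x,r)\le s\}$. By \eqref{E:doub}, $\beta(x,r)\approx s$ exactly when $r\approx\tau(x,s)$, and
\begin{equation}\label{E:tau}
\lambda^{\eta}\lesssim\tau(x,\lambda s)/\tau(x,s)\lesssim\lambda^{K}\qquad(\lambda\ge1).
\end{equation}
Since $\beta(x,r)\le r$, we have $\tau(x,s)\ge s$. Also $\tau(x,s)$ is at most a multiple of $s^{\eta}$, the multiple depending on the chart.

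For each $(x,s)$ write $\tau=\tau(x,s)$, and fix a $Cs$-flat function $h=h_{x,s}$ on $B(x',4\tau)$ with $h(x')=x_n$. Define
\[
\B(x,s)=\{\tilde x\in M:\ |\tilde x'-x'|<\tau,\ |\Re(\tilde x_n-h(\tilde x'))|<s\}.
\]
This set has measure $c_ns\tau^{2n-2}$, and $|\tilde x_n-h(\tilde x')|\lesssim s$ on it.

\begin{Prop}\label{P:balls}
\emph{(a)} If $\tilde x\in\B(x,s)$, then $\tau(\tilde x,s)\approx\tau(x,s)$.

\emph{(b)} There is a $\lambda_0=\lambda_0(n,K)\ge2$ such that $\B(\tilde x,\tilde s)\subset\B(x,\lambda_0s)$ whenever $\tilde s\le2s$ and $\B(\tilde x,\tilde s)$ meets $\B(x,s)$.
\end{Prop}
\begin{proof}
(a) Let $\tilde h,\tilde\tau$ belong to $(\tilde x,s)$. Adding a constant of size $O(s)$ to $h$, we see that $\beta(\tilde x,3\tau)\lesssim s$. So $\tilde\tau\gtrsim\tau$. If $\tilde\tau\ge\tau$, Lemma \ref{L:flat}(b) on $B(\tilde x',3\tau)$ gives $|\tilde h(x')-x_n|\lesssim s$. Adding a constant to $\tilde h$ then gives $\beta(x,3\tilde\tau)\lesssim s$, so $\tilde\tau\lesssim\tau$.

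(b) Now let $\tilde h,\tilde\tau$ belong to $(\tilde x,\tilde s)$, and let $\xi$ be a common point of the two balls. By (a), $\tilde\tau\lesssim\tau$. So $B(\tilde x',4\tilde\tau)$ and $B(x',4\tau)$ lie in $B(x',C\tau)$. For large $\lambda$, \eqref{E:tau} and Lemma \ref{L:flat}(c) show that $H=h_{x,\lambda s}$ is $s'$-flat on this last ball, with $s'=C\lambda^{1-\eta^2}s$. By Lemma \ref{L:flat}(b), $|H-h|\lesssim s'$ at $\xi'$. Hence $|H-\tilde h|\lesssim s'$ at $\xi'$, and therefore on $B(\tilde x',\tilde\tau)$. Since $s'/(\lambda s)\to0$ as $\lambda\to\infty$, the inclusion holds for large $\lambda$.
\end{proof}

By (b), \eqref{E:tau} and the Vitali covering argument, the uncentered maximal operator $\mathcal M$ associated with the small balls $\B(x,s)$ is bounded on $L^p(dx)$ for $p>1$.

\subsection{Cells}
For $z=(x,s)$ with $s>0$, and $h,\tau$ as above, let
\[
\T_\theta(z)=\{\zeta\in\C^n:\ |\zeta'-x'|<\theta\tau,\ |\zeta_n-h(\zeta')-is|<\theta s\}.
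\]
By Lemma \ref{L:flat}(c) we can fix $\theta_0=\theta_0(n,K)\le1/4$ so that the \emph{cell} $\T(z)=\T_{\theta_0}(z)$ satisfies
\begin{equation}\label{E:cell}
\T(z)\subset\B(x,s)\times(3s/4,5s/4),\qquad|\T(z)|\approx s\,|\B(x,s)| .
\end{equation}
The holomorphic coordinates $\zeta'/\tau$ and $(\zeta_n-h(\zeta'))/s$ have constant Jacobian, and they turn the cell into the product of a ball and a disc of radius $\theta_0$. They give the metric
\[
|X|_z^2=\tau^{-2}|X'|^2+s^{-2}|X_n-dh(X')|^2 .
\]
By Lemma \ref{L:flat}(a), for small $s$,
\begin{equation}\label{E:diam}
\operatorname{diam}\T(z)\le s^{\eta/2},\qquad|X|_z\ge s^{-\eta/2}|X| .
\end{equation}

Suppose that $\T(z)$ and $\T(\tilde z)$ share a point $\zeta$. Then $s\approx\tilde s$, and $\tau\approx\tilde\tau$ by Proposition \ref{P:balls}(a). By Lemma \ref{L:flat}(b), $|\nabla(h-\tilde h)|\lesssim s/\tau$ on $B(\zeta',2\min(\tau,\tilde\tau))$. Thus the two metrics are comparable at $\zeta$. Moreover, if $\theta$ is small and $\T_\theta(z)$ meets $\T_\theta(\tilde z)$, then $z\in\T_{C\theta}(\tilde z)$.

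Fix a small $r_1$ and consider the pseudoconvex open set
\[
\Omega=\{|z|<r_1,\ \rho(z)>0\}.
\]
Choose a maximal family of points $z_j\in\Omega$ for which the sets $\T_\theta(z_j)$ are disjoint, where $C\theta=\theta_0/2$. Then the half cells $\T_{\theta_0/2}(z_j)$ cover $\Omega$. Each $\T_j=\T(z_j)$ meets a bounded number of the others, as one sees by comparing volumes through \eqref{E:cell} and Proposition \ref{P:balls}(b). Fix cutoffs $0\le\chi_j\le1$, compactly supported in $\T_j$ and equal to $1$ on the half cell, with bounded $C^2$ norms in the coordinates of the cell.

A positive measurable function $w$ on $\Omega$ is called \emph{$N$-regular} if $w(\zeta)\le Nw(\tilde\zeta)$ whenever $\zeta,\tilde\zeta\in\Omega$ lie in the same $\T_j$.

\section{Plurisubharmonic functions with large Hessian}\label{S:psh}

We write $\Lv(\Phi;X)=\sum\Phi_{j\bar k}X_j\overline X_k$. Let $\psi$ be a smooth radial function on $\C^{n-1}$ with integral $1$, positive in the open unit ball and zero outside it. Let $\psi_r$ be its dilate to radius $r$, again with integral $1$.

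\subsection{The Levi form at a given scale}
\begin{Lem}\label{L:levi}
Given $C_1$, there are $c,\eps_1>0$, depending only on $n,K,C_1$, such that the following holds for $\eps\le\eps_1$ and small $r$. If $h(x')=x_n$ and $h$ is $C_1\beta(x,r)$-flat on $B(x',2r)$, then $q=-\rho(\cdot,h(\cdot))$ satisfies
\[
\Lv(q*\psi_r;X')\ge c\,\beta(x,r)\,r^{-2}|X'|^2\qquad\text{at }x'.
\]
\end{Lem}
\begin{proof}
Otherwise there are charts with $\eps_j\to0$, and data $x_j,h_j,r_j$, for which the inequality fails with $c=1/j$. We may take $r_j$ as small as we wish in relation to the $j$-th chart. Put $s_j=\beta(x_j,r_j)$ and
\[
q_j(\xi)=-s_j^{-1}\rho\big(x_j'+r_j\xi,\,h_j(x_j'+r_j\xi)\big).
\]
By Lemma \ref{L:flat}(c), a subsequence converges uniformly on $|\xi|<3/2$ to a continuous function $q_\infty$ with $q_\infty(0)=0$.

We claim that $q_\infty$ is plurisubharmonic. Fix $Y>C_1+1$, and move the graph of $h_j$ by $iYs_je_n$. By \eqref{E:shift}, the distance from the moved point to $M$, measured within the complex line parallel to $e_n$, is $s_j(Y-q_j)(1+O(\eps_j))$. On a pseudoconvex set, minus the logarithm of such a distance is plurisubharmonic. Hence so is $-Y\log(1-q_\infty/Y)$. Letting $Y\to\infty$ proves the claim.

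The failure of the inequality gives a unit vector $e$ with $\int\psi\,\Lv(q_\infty;e)\le0$. So the positive measure $\Lv(q_\infty;e)$ vanishes in the unit ball. Being continuous, $q_\infty$ is then harmonic on each line parallel to $e$. Write $q_\infty(\zeta e)=\Im f(\zeta)$ for $|\zeta|<1$, with $f$ holomorphic and $f(0)=0$. By \eqref{E:shift}, the function $h_j(x_j'+r_j\zeta e)+s_jf(\zeta)$ is $o(s_j)$-flat on the disc $|\zeta|<1/2$. Thus $\beta_*(x_j,r_j/2)=o(s_j)$, contrary to \eqref{E:doub}.
\end{proof}

\subsection{The construction on one cell}
\begin{Prop}\label{P:cell}
Let $a\ge a_0(n,K)$ and $\eps\le\eps(a,n,K)$. On each cell $\T(z)$ there is a smooth function $\Phi$ with
\[
|\Phi+a\log\rho|\le C,\qquad\Lv(\Phi;X)\ge c\,a^{2\eta^2}|X|_z^2 .
\]
The constants $c$ and $C$ do not depend on $a$.
\end{Prop}
\begin{proof}
Let $z=(x,s)$, $h=h_{x,s}$ and $q=-\rho(\cdot,h(\cdot))$. For $\zeta\in B(x',\tau)$ let $x_\zeta=(\zeta,h(\zeta)+iq(\zeta))$, which is a point of $\B(x,s)$. Put
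\[
\ell(\zeta)=\tau(x_\zeta,s/a),\qquad\text{so that}\quad\ell(\zeta)\lesssim a^{-\eta}\tau
\]
by \eqref{E:tau} and Proposition \ref{P:balls}(a). We shall smooth $q$ at the scale $\ell$.

Let $r\le\tau$, and let $h_1$ be $C\beta(x_\zeta,r)$-flat on $B(\zeta,2r)$, with graph through $x_\zeta$. Lemma \ref{L:flat}(b) gives $|h-h_1|\lesssim s$ on $B(\zeta,3r/2)$. By \eqref{E:shift}, on this ball
\begin{equation}\label{E:split}
q=q_1+H+O(\eps s),\qquad q_1=-\rho(\cdot,h_1(\cdot)),\quad H=\Im(h_1-h).
\end{equation}
The function $H$ is pluriharmonic.

If $\tilde\zeta\in B(x',\tau)$ and $|\tilde\zeta-\zeta|\le r$, the graph of $h_1+b$ passes through $x_{\tilde\zeta}$ for a constant $b=O(s)$. Evaluating \eqref{E:shift} at $\tilde\zeta$ gives $|\Im b|\lesssim\beta(x_\zeta,r)+\eps s$. A second use of \eqref{E:shift} gives
\[
\beta(x_{\tilde\zeta},r)\lesssim\beta(x_\zeta,r)+\eps s .
\]
The same holds with $\zeta$ and $\tilde\zeta$ interchanged. If $\eps a$ is small, we conclude that $\ell(\tilde\zeta)\approx\ell(\zeta)$ whenever $|\tilde\zeta-\zeta|\le\ell(\zeta)$.

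The usual Whitney construction now gives a partition of unity $\{\vartheta_l\}$ on $B(x',\tau/2)$ with these properties. Each $\vartheta_l\geq0$ is supported in a ball $B(\zeta_l,\ell_l)$ with $\ell_l=\ell(\zeta_l)$, these balls have bounded overlap, and $|\nabla^j\vartheta_l|\lesssim\ell_l^{-j}$ for $j\le2$. For a small constant $\kappa$, set
\[
\tilde q=\sum_l\vartheta_l\cdot(q*\psi_{\kappa\ell_l}).
\]

Fix $\zeta\in B(x',\tau/2)$. Write $\ell=\ell(\zeta)$ and $s_1=\beta(x_\zeta,\kappa\ell)$, so that $\kappa^Ks/a\lesssim s_1\lesssim s/a$. Apply \eqref{E:split} with $r=C\kappa\ell$, where $C\ell\ge\ell_l$ for every $l$ that contributes at $\zeta$. Radial averaging reproduces $H$. Hence, near $\zeta$,
\[
\tilde q-H=\sum_l\vartheta_lu_l,\qquad u_l=(q-H)*\psi_{\kappa\ell_l}.
\]
Suppose $\eps$ is small compared with $\kappa^K/a$. Then \eqref{E:split} and Lemma \ref{L:levi} give, at $\zeta$,
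\[
|u_l|+\kappa\ell\,|\nabla u_l|\lesssim s_1,\qquad\Lv(u_l;X')\gtrsim s_1(\kappa\ell)^{-2}|X'|^2 ,
\]
with constants independent of $\kappa$. Therefore
\[
\Lv(\tilde q;X')\ge s_1\ell^{-2}(c\kappa^{-2}-C\kappa^{-1})|X'|^2 .
\]
We fix $\kappa=\kappa(n,K)$ so small that the first term dominates. At $\zeta$ we then have
\begin{equation}\label{E:qt}
|\tilde q-q|\lesssim\frac sa,\qquad\Lv(\tilde q;X')\gtrsim\frac{s\,|X'|^2}{a\ell^2},\qquad|\nabla\tilde q|\lesssim\frac s\ell\Big(\frac\ell\tau\Big)^\eta .
\end{equation}
For the last bound, subtract the constant $q(\zeta)$ from $q$ in the definition of $\tilde q$, and use Lemma \ref{L:flat}(c).

On $\T(z)$ let $v=\zeta_n-h(\zeta')$, $\tilde\rho=\Im v-\tilde q(\zeta')$ and $\Phi=-a\log\tilde\rho$. By \eqref{E:shift} and \eqref{E:qt}, $\tilde\rho=\rho+O(s/a)$. Since $\rho\approx s$, this gives $|\Phi+a\log\rho|\le C$. Moreover
\[
\Lv(\Phi;X)=\frac a{\tilde\rho}\,\Lv(\tilde q;X')+\frac a{\tilde\rho^2}\,|\partial\tilde\rho(X)|^2
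\gtrsim\frac{|X'|^2}{\ell^2}+\frac a{s^2}\Big|\frac{dv(X)}{2i}-\partial\tilde q(X')\Big|^2 .
\]
Finally $\tau^{-1}|X'|$ and $s^{-1}|\partial\tilde q(X')|$ are both $O(a^{-\eta^2}|X'|/\ell)$. This proves the lower bound.
\end{proof}

\begin{Cor}\label{C:patch}
Let $a\ge a_0(N,n,K)$ and $\eps\le\eps(a,n,K)$. For every $N$-regular $w$ there is a smooth function $\Psi$ on $\Omega$ with
\[
|\Psi+a\log\rho-\log w|\le C_N,\qquad\Lv(\Psi;X)\ge c\,a^{2\eta^2}|X|_{z_j}^2\ \text{ on }\T_j\cap\Omega .
\]
Here $C_N$ depends only on $N$, $n$ and $K$.
\end{Cor}
\begin{proof}
Let $\Phi_j$ be the function on $\T_j$ given by Proposition \ref{P:cell}. Take for $\Psi$ the regularized maximum \cite[I.5.18]{De} of the functions
\[
\Phi_j+\log w(z_j)+A(\chi_j-1).
\]
We recall that the regularized maximum is smooth, convex and nondecreasing, commutes with adding a constant, and is within $1$ of the maximum. It ignores any argument that is more than $2$ below the maximum. If $A=A(N,n,K)$ is large, the $j$-th function is ignored near $b\T_j$, so $\Psi$ is smooth. Its Hessian is at least a convex combination of the Hessians of the arguments. For large $a$ the Hessian of $A\chi_j$ is absorbed by that of $\Phi_j$.
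\end{proof}

\subsection{Pseudoconvex neighborhoods}
The next lemma is of a familiar kind; compare \cite{Si}. Let $\delta$ be the signed distance to $bD$, positive in $D$.

\begin{Lem}\label{L:nbhd}
Suppose $bD$ is covered by $(K,\eps)$-charts, with $\eps\le\eps(n,K)$. For all small $s$ there is a pseudoconvex open set $D_s$ with
\[
\{\delta>-s/5\}\subset D_s\subset\{\delta>-s/2\}.
\]
\end{Lem}
\begin{proof}
Cover $bD$ by finitely many small open sets $U_j$, each inside a chart, on which $\rho=m_j\delta\,(1+O(\eps))$ with a constant $m_j\approx1$. Take $\Psi$ from Corollary \ref{C:patch} with $w=1$, and set, in the coordinates of that chart,
\[
\Psi_j(z)=a^{-1}\Psi(z+im_jse_n)+\log m_j .
\]
If $a$ is large and $\eps$ is small, then $|\Psi_j+\log(\delta+s)|\le1/100$ on $U_j\cap\{|\delta|<s/2\}$. By \eqref{E:diam}, the least eigenvalue of the Hessian of $\Psi_j$ tends to infinity as $s\to0$.

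Choose cutoffs $0\le\xi_j\le1$, compactly supported in $U_j$, such that the interiors of the sets $\{\xi_j=1\}$ cover $bD$. For small $s$, the function $F=\max_j\big(\Psi_j+(\xi_j-1)/20\big)$ is continuous and plurisubharmonic on $\{|\delta|<s/2\}$, and it is within $1/100$ of $-\log(\delta+s)$. The set $D_s=D\cup\{F<-\log(3s/4)\}$ has the required inclusions. It is locally pseudoconvex, hence pseudoconvex.
\end{proof}

\section{Estimates for the Bergman projection}\label{S:berg}

Let $m$ be a positive integer, $a=2m-1$ and $d\nu=dx\,dy/y$. Let $\Pb$ be the orthogonal projection of $L^2(\Omega,d\nu)$ onto the subspace of functions $y^mV$ with $V$ holomorphic. Up to conjugation by $y^m$, this is the Bergman projection with weight $\rho^a$.

We use H\"ormander's theorem in the following form \cite[VIII.6]{De}. If $\Psi$ is smooth and strictly plurisubharmonic on a pseudoconvex open set, and $\alpha$ is a $\db$-closed $(0,1)$-form, then $\db v=\alpha$ has a solution with
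\[
\int|v|^2e^{-\Psi}\le\int|\alpha|_\Psi^2\,e^{-\Psi},
\]
provided the right side is finite. Here $|\cdot|_\Psi$ is the norm dual to $\Lv(\Psi;\cdot)^{1/2}$.

\subsection{Regular weights}
\begin{Prop}\label{P:weight}
Let $m\ge m_0(N,n,K)$ and $\eps\le\eps(m,n,K)$. For every $N$-regular $w$ and every $\Gamma\in L^2(\Omega,d\nu)$,
\[
\int_\Omega|\Pb\Gamma|^2w\,d\nu\le C_N\int_\Omega|\Gamma|^2w\,d\nu .
\]
\end{Prop}
\begin{proof}
Truncation preserves $N$-regularity, so we may assume that $w$ and $1/w$ are bounded. We may also replace $w$ by the comparable weight $\sum\chi_jw(z_j)/\sum\chi_j$. Then $w$ is smooth, and $|\partial w(X)|\le C_Nw\,|X|_{z_j}$ on $\T_j$.

Let $W=\Pb\Gamma=y^mV$, and solve $\db v=V\db w$ with the weight $\Psi$ of Corollary \ref{C:patch}. Since $e^{-\Psi}$ is comparable to $y^a/w$ with constants independent of $a$,
\[
\int|y^mv|^2w^{-1}d\nu\le C_Na^{-2\eta^2}\int|W|^2w\,d\nu\le\tfrac14\int|W|^2w\,d\nu
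\]
for large $m$. The function $Ww-y^mv$ lies in the range of $\Pb$, so it is orthogonal to $W-\Gamma$. With norms taken in $L^2(w\,d\nu)$, the Cauchy-Schwarz inequality gives $\|W\|^2\le\frac12\|W\|^2+\frac32\|\Gamma\|\,\|W\|$.
\end{proof}

We shall apply this to two weights, both $N$-regular with $N=N(n,K)$. We now fix $m=m(n,K)\ge2n+1$ large enough for this $N$. We assume $\eps$ so small that Proposition \ref{P:weight} and Lemma \ref{L:nbhd} hold.

\subsection{Square functions}
For $r>0$ let
\[
R_j=\{x=(z',t):|z'|<jr,\ |t|<jr\},\qquad\Rh_j=R_j\times(0,r).
\]
We take $r$ so small that $R_{10}\times(0,20r)$, and every cell that meets it, lies in $\Omega$. For functions on $\R^{2n-1}\times(0,\infty)$ define
\[
\|\Gamma\|_{\E^p}=\Big\|\Big(\int_0^\infty|\Gamma(x,y)|^2\frac{dy}y\Big)^{1/2}\Big\|_{L^p(dx)} .
\]

\begin{Prop}\label{P:Ep}
Let $r$ be small and $1<p<\infty$. If $\Gamma\in\E^2$ is supported in $\Rh_3$, then
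\[
\|\one_{\Rh_3}\Pb\Gamma\|_{\E^p}\le C(p,n,K)\,\|\Gamma\|_{\E^p}.
\]
\end{Prop}
\begin{proof}
By self-adjointness we may assume $p>2$. Let $f\ge0$ be supported in $R_3$, with $\|f\|_{(p/2)'}=1$. Fix a small $s_0$, depending on the chart, and let
\[
w(x,y)=A\|f\|_1+\sup\Big\{\frac1{|\B(\tilde x,s)|}\int_{\B(\tilde x,s)}f\ :\ x\in\B(\tilde x,s),\ y<s\le s_0\Big\}.
\]
Here $A$ is an upper bound for $|\B(\tilde x,s)|^{-1}$ when $s\ge s_0/\lambda_0$.

This weight is $N$-regular. Indeed, if a ball $\B(\tilde x,s)$ with $s\le s_0/\lambda_0$ competes in the supremum at one point of a cell, then $\B(\tilde x,\lambda_0s)$ competes at all its points, by \eqref{E:cell} and Proposition \ref{P:balls}(b). The larger balls are accounted for by the term $A\|f\|_1$.

Let $W=\Pb\Gamma$. If $\T_j$ meets $\Rh_3$, the mean value inequality in the coordinates of the cell bounds $|W|^2$ on the half cell by a multiple of its average over $\T_j$. By \eqref{E:cell}, the average of $f$ over $\T_j$ is $O(\inf_{\T_j}w)$. Summing over $j$ and using Proposition \ref{P:weight}, we get
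\[
\int_{\Rh_3}|W|^2f\,d\nu\lesssim\int_\Omega|W|^2w\,d\nu\lesssim\int|\Gamma|^2w\,d\nu
\le\|\Gamma\|_{\E^p}^2\,\big(\|\mathcal Mf\|_{(p/2)'}+A|R_3|\big).
\]
We take $r$ so small that $A|R_3|\le1$, and then take the supremum over $f$.
\end{proof}

\subsection{Decay}
From now on $C_*$ and $O_*(\cdot)$ involve constants that may depend on $D$, $\omega$, the charts and $r$, but not on the functions being estimated. We write $V^{(j)}=\partial^jV/\partial z_n^j$.

\begin{Prop}\label{P:decay}
Let $\Gamma\in\E^2$ be supported in $\Rh_2$, with $\|\Gamma(\cdot,y)\|_{L^1}\le\Lambda$ for all $y$. Let $W=\Pb\Gamma=y^mV$. Then
\begin{itemize}
\item[(a)] $\int_{\Omega\setminus\Rh_3}|W|^2d\nu\le C_*\Lambda^2$;
\item[(b)] $|W|\le C_*\Lambda\,y^{-2n}$ on $R_9\times(0,9r)$;
\item[(c)] $|V^{(m)}|\le C_*\Lambda\,y^{1-2m}$ on $\big(R_9\times(0,9r)\big)\setminus\Rh_3$.
\end{itemize}
\end{Prop}
\begin{proof}
By \eqref{E:diam}, the weight
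\[
w(z)=y^{-2n-1}\big(y^{\eta/2}+\dist(z,\Rh_2)\big)^{2(4n+1)/\eta}
\]
is $N$-regular. It satisfies $w\ge y^{2n}$, with equality on $\Rh_2$, and $w\ge y^{-2n-1}/C_*$ outside $\Rh_3$.

Let $b_z$ be the indicator function of the Euclidean ball of radius $\rho(z)/4$ about $z$, divided by its volume. Both $\rho$ and $w$ vary by bounded factors on this ball. By the mean value property $\Pb\Gamma=\Pb\tilde\Gamma$, where
\[
\tilde\Gamma(\zeta)=\rho(\zeta)^{1-m}\int\Gamma(z)\,y^{m-1}b_z(\zeta)\,dx\,dy .
\]
Schur's test shows that $\tilde\Gamma\in L^2(d\nu)$. Minkowski's inequality gives
\[
\|\tilde\Gamma\|_{L^2(w\,d\nu)}\lesssim\int|\Gamma|\,y^{-1/2}\,dx\,dy\lesssim\Lambda .
\]
Hence $\int|W|^2w\,d\nu\lesssim\Lambda^2$ by Proposition \ref{P:weight}, which proves (a). Cauchy's estimates on the same Euclidean balls give
\[
|W|^2+|y^{2m}V^{(m)}|^2\lesssim\Lambda^2\,y^{1-2n}/w ,
\]
and (b) and (c) follow.
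\end{proof}

\section*{Part II: The Cauchy-Szeg\H o projection}

\section{Proofs of the main results}\label{S:proof}

\subsection{Reduction to a local statement}
Let $D$ be as in Theorem \ref{T:lip}. We use finitely many of the charts. The origin may be placed at any boundary point, in a chart that contains a neighborhood of that point of fixed size. Then one value of $r$ serves for all origins. Norms of functions on $bD$ are taken with respect to $\omega\,d\sigma$.

\begin{Prop}\label{P:local}
Let $1<p<2$, let $\eps\le\eps(n,K)$, and let $r$ be small. For every $g\in L^2(bD)$ supported in $R_1$ we can write
\begin{equation}\label{E:dec}
\Sw g=f+\Sw g_1+e ,
\end{equation}
where $g_1$ is supported in $R_5$ and
\begin{equation}\label{E:decb}
\|f\|_p\le C_*\|g\|_p,\quad\|e\|_2\le C_*\|g\|_1,\quad\|g_1\|_k\le C\eps\|g\|_k\ \ (k=p,2).
\end{equation}
The constant $C$ depends only on $p$, $n$ and $K$.
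\end{Prop}

\noindent\emph{Proof of Theorem \ref{T:lip}.} By duality we may assume $1<p<2$. Choose origins forming a maximal $cr$-separated subset of $bD$. The corresponding sets $R_1$ cover $bD$, and the sets $R_5$ have overlap bounded in terms of $n$ and $K$. Split any $g\in L^2(bD)$ into disjointly supported pieces, one in each $R_1$, and add the resulting decompositions. We obtain \eqref{E:dec} and \eqref{E:decb} for $g$, with a larger $C=C(p,n,K)$.

Choose $\eps$ so that $C\eps\le1/2$, and apply the decomposition again to $g_1$, and so on. Since $\|\cdot\|_1\le C_*\|\cdot\|_p$ and $\|\cdot\|_p\le C_*\|\cdot\|_2$ on $bD$, after $L$ steps we have
\[
\|\Sw g\|_p\le C_*\sum_{l<L}2^{-l}\|g\|_p+C_*2^{-L}\|g\|_2 .
\]
Let $L\to\infty$.\qed
\medskip

\noindent\emph{Proof of Theorem \ref{T:main}.} Fix a finite cover by $(K,1)$-charts, and let $\eps>0$. At a point $x_0\in M$, keep $z'$ and replace $z_n$ by a complex affine function of $z$ whose imaginary part is the linearization of $\rho$ at $x_0$. This change has bounded distortion, and it preserves graphs over $z'$. Near $x_0$ the boundary is now the graph of a function with Lipschitz constant at most $\eps$. We extend that function to $\R^{2n-1}$ with the same constant. The new function $\tilde\rho$ satisfies $|\tilde\rho|\approx|\rho|$ near $x_0$.

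By Lemma \ref{L:flat}(a), the graph of a nearly optimal competitor for $\beta(x,r)$ stays within $O(r)$ of $x$ over $B(x',r/2)$. So for $x$ near $x_0$ and small $r$, the new quantities satisfy $\tilde\beta(x,r/2)\lesssim\beta(x,r)$. In the same way $\beta_*(x,r/2)\lesssim\tilde\beta_*(x,r)$. By \eqref{E:doub}, both $\tilde\beta$ and $\tilde\beta_*$ are comparable to $\beta$. Thus $bD$ is covered by $(K',\eps)$-charts with $K'$ independent of $\eps$, and Theorem \ref{T:lip} applies for every $p$.\qed
\medskip

It remains to prove Proposition \ref{P:local}.

\subsection{Cauchy integrals on vertical lines}
For fixed $z'$ let $\gamma(t)=t+i\varphi(z',t)$, and define
\[
Q_yg(z',t)=\frac{m!\,y^m}{2\pi i}\int_\R\frac{g(z',\xi)\,\gamma'(\xi)\,d\xi}{(\gamma(\xi)-\gamma(t)-iy)^{m+1}},\qquad\Qt_y=(-1)^mQ_y^* ,
\]
where the adjoint is taken in $L^2(dx)$. Write $Qg(x,y)=Q_yg(x)$, and likewise $\Qt g$. With respect to $d\nu$, the adjoint of $\Qt$ is
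\[
\Qt^*W=(-1)^m\int_0^\infty Q_y\big(W(\cdot,y)\big)\,\frac{dy}y .
\]

\begin{Lem}\label{L:Q}
Let $\eps\le1/8$ and $1<p<\infty$. The operators $Q$ and $\Qt$ map $L^p(dx)$ to $\E^p$ with norms at most $C$, and $Q-\Qt$ has norm at most $C\eps$, where $C=C(p,m)$. The $\Qt_y$ are uniformly bounded on $L^1(dx)$.
\end{Lem}
\begin{proof}
We may fix $z'$. For any $\gamma(t)=t+b(t)$ with $b$ complex-valued and $\|b'\|_\infty\le1/4$, let $\Theta^\gamma_y$ be the operator with kernel
\[
k_y(t,\xi)=\frac{m!\,y^m}{2\pi i}\,(\gamma(\xi)-\gamma(t)-iy)^{-m-1}.
\]
Then $|k_y|+y|\nabla k_y|\lesssim y(y+|t-\xi|)^{-2}$. Also $\Theta_y^\gamma\gamma'=0$, where $\gamma'$ is bounded and $\Re\gamma'\ge3/4$. Under these conditions the $T(b)$ theorem for square functions \cite{Se} says that $\Theta^\gamma$ maps $L^2(\R)$ to $L^2(dt\,dy/y)$, with a uniform bound. Vector-valued Calder\'on-Zygmund theory then gives a uniform bound from $L^p$ to $\E^p$.

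The operator $\Theta^\gamma$ depends holomorphically on $b$. By the Schwarz lemma, it differs in norm by $O(\|b'\|_\infty)$ from the operator with $b=0$. For our curve $\gamma$, a direct computation gives
\[
Q_yg=\Theta_y^\gamma(\gamma'g),\qquad\Qt_yg=\overline{\gamma'}\;\Theta_y^{\bar\gamma}g .
\]
The lemma follows, since $|\gamma'-1|\le\eps$.
\end{proof}

For $V$ holomorphic in $\Omega$ and $0<y_0<r$, set
\[
J_{y_0}V(z)=(-1)^m\int_{y_0}^ry^{2m-1}\,V^{(m)}(z+2iye_n)\,dy .
\]

\begin{Lem}\label{L:J}
Suppose $W=y^mV$ satisfies $|W|\le\Lambda y^{-2n}$ on $R_9\times(0,9r)$. Then for $1\le j\le5$, uniformly in $y_0$,
\[
J_{y_0}V=\Qt^*\big(\one_{y>y_0}\one_{\Rh_{j+1}}W\big)+O_*(\Lambda)\qquad\text{on }R_j .
\]
\end{Lem}
\begin{proof}
Express $V^{(m)}(z',\gamma(t)+2iy)$ by Cauchy's formula on the region
\[
\{\gamma(\xi)+iy_1:\ |\xi|<(j+1)r,\ y<y_1<3r\}.
\]
The bottom side contributes $y^{-2m}Q_y(\one_{R_{j+1}}W(\cdot,y))$. The other sides are at distance at least $cr$ from the point, and they contribute $O_*(\Lambda y^{-m-2n})$. Multiply by $(-1)^my^{2m-1}$ and integrate, using $m\ge2n+1$.
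\end{proof}

Fix a smooth function $\chi$ on $\C^n$, with $0\le\chi\le1$, equal to $1$ on $R_4\times(-2r,2r)$ and supported in $R_5\times(-3r,3r)$. Put $c_m=4^m/(2m-1)!$.

\begin{Lem}\label{L:u}
Let $u\in A(D)$ and $U=y^mu^{(m)}$. Then $\|U\|_{L^2(\Omega,d\nu)}\le C_*\|u\|_2$, and
\begin{align}
u&=c_m\Qt^*(\one_{\Rh_2}U)+O_*(\|u\|_2)&&\text{a.e. on }R_1,\label{E:u1}\\
U&=Q(\chi u)+O_*\big(y^mI(z')\big)&&\text{on }\Rh_3,\label{E:u2}
\end{align}
where $I\ge0$ and $\int I(z')\,dz'\le C_*\|u\|_2$.
\end{Lem}
\begin{proof}
By Dahlberg's theorems \cite{Da1}, \cite{Da2}, a harmonic function on a bounded Lipschitz domain that is continuous up to the boundary satisfies
\[
\int_D\big(|u|^2+\delta\,|\nabla u|^2\big)\le C_*\int_{bD}|u|^2\,d\sigma .
\]
Interior estimates now give the bound for $U$. They also give $|u^{(j)}|\le C_*y^{-j-n}\|u\|_2$ for $j\le2m$.

Since $u$ is uniformly continuous, $y^ju^{(j)}\to0$ uniformly as $y\to0$, for $j\ge1$. So Taylor's formula on the vertical segment from $x+2ire_n$ to $x$ gives
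\[
u(x)=\sum_{j<2m}\frac{(-2ir)^j}{j!}\,u^{(j)}(x+2ire_n)+c_m\lim_{y_0\to0}J_{y_0}u^{(m)}(x).
\]
The sum is $O_*(\|u\|_2)$, and \eqref{E:u1} follows from Lemmas \ref{L:J} and \ref{L:Q}.

For \eqref{E:u2}, apply the Cauchy-Pompeiu formula to $\chi u$ in the variable $z_n$, on the region above $\gamma$, and differentiate $m$ times. The area term is taken over a set at distance at least $cr$ from $\Rh_3$. It is therefore $O_*(I(z'))$, where $I(z')$ is the integral of $|u|$ over the slice of $\Omega$ above $z'$.
\end{proof}

\subsection{Proof of Proposition \ref{P:local}}
Write $\omega\,d\sigma=\omega_0\,dx$. If $r$ is small, then $\omega_0$ is a constant times $1+O(\eps)$ on $R_9$. Multiplying $\omega$ by a constant, we may assume that $\omega_0=1+O(\eps)$ there. Define
\[
\Gamma=\one_{\Rh_2}\Qt(\omega_0g),\qquad W=\Pb\Gamma=y^mV,\qquad W_0=\one_{\Rh_3}W ,
\]
and
\[
f=c_m\,\chi\,\Qt^*W_0,\qquad g_1=c_m\,\omega_0^{-1}\chi\,Q^*W_0-f .
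\]
For $k=p,2$, Lemma \ref{L:Q} and Proposition \ref{P:Ep} give $\|W_0\|_{\E^k}\le C\|g\|_k$. Hence $\|f\|_k\le C\|g\|_k$ and $\|g_1\|_k\le C\eps\|g\|_k$. By Lemma \ref{L:Q}, Proposition \ref{P:decay} applies with $\Lambda\approx\|g\|_1$.

Since $e=\Sw(g-f-g_1)+(\Sw f-f)$, it suffices to prove that
\begin{equation}\label{E:two}
\|\Sw(g-f-g_1)\|_2\le C_*\|g\|_1\quad\text{and}\quad\dist_{L^2}(f,\mathcal H^2)\le C_*\|g\|_1 .
\end{equation}

\emph{The first inequality.} Let $u\in A(D)$ and $U=y^mu^{(m)}$. Write $[\cdot,\cdot]$ for the inner product of $L^2(d\nu)$, and $\equiv$ for equality up to $O_*(\|u\|_2\|g\|_1)$. Then
\begin{align*}
\int u\,\bar g\,\omega\,d\sigma&\equiv c_m[U,\Gamma]=c_m[U,W]\equiv c_m[U,W_0]\\
&\equiv c_m[Q(\chi u),W_0]=\int u\,\overline{(f+g_1)}\,\omega\,d\sigma .
\end{align*}
The first step is \eqref{E:u1}. The second holds because $U$ lies in the range of $\Pb$. The third is Proposition \ref{P:decay}(a). The fourth follows from \eqref{E:u2}, because $y^{m-1}|W_0|\le C_*\|g\|_1$ by Proposition \ref{P:decay}(b). As $A(D)$ is dense in $\mathcal H^2$, the first inequality in \eqref{E:two} follows.
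\smallskip

\emph{The second inequality.} Let $y_l=2^{-l}r$. Apply Lemma \ref{L:J} with $j=5$, and use Proposition \ref{P:decay}(a) and Lemma \ref{L:Q} to remove the part of $W$ outside $\Rh_3$. This gives
\[
\limsup_{L\to\infty}\|f-c_m\chi J_{y_L}V\|_2\le C_*\|g\|_1 .
\]
Now $\chi J_{y_L}V=(-1)^m\sum_{l=1}^Lv_l$, where
\[
v_l(z)=\chi(z)\int_{y_l}^{2y_l}y^{2m-1}V^{(m)}(z+2iye_n)\,dy .
\]
The integral is holomorphic where $\rho>-y_l$. Extended by zero, $v_l$ is thus smooth on the set $D_{cy_l}$ of Lemma \ref{L:nbhd}, for a suitable $c$.

At a point of this set where $\nabla\chi\ne0$, the point $z+2iye_n$ lies outside $\Rh_3$, at a height between $y_l$ and $5r$. So Proposition \ref{P:decay}(c) gives $|\db v_l|\le C_*y_l\|g\|_1$. By H\"ormander's theorem with the weight $|z|^2$, there is a $b_l$ with $\db b_l=\db v_l$ on $D_{cy_l}$ and
\[
\|b_l\|_{L^2(D_{cy_l})}\le C_*y_l\|g\|_1 .
\]
For $x\in bD$ let $B_x$ be the Euclidean ball in $\C^n$ of radius $cy_l/5$ about $x$. The interior estimate for $\db$ reads
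\[
|b_l(x)|^2\le C_*\Big(y_l^{-2n}\int_{B_x}|b_l|^2+y_l^2\sup_{B_x}|\db b_l|^2\Big).
\]
Integrating over $bD$, we find $\|b_l\|_{L^2(bD)}\le C_*y_l^{1/2}\|g\|_1$. Each $v_l-b_l$ is holomorphic near $\overline D$, and $\sum y_l^{1/2}<\infty$. This proves the second inequality in \eqref{E:two}, and with it the proposition.\qed

\section{Examples and sharpness}\label{S:ex}

\subsection{Proof of Corollary \ref{C:main}}
(a) If $\beta\approx\beta_*\approx r^2$, then \eqref{E:doub} holds. Suppose that $D$ has a $C^{1,1}$ defining function $\varrho$ with $\varrho-c|z|^2$ plurisubharmonic near $bD$, and use a unitary chart. The complex tangent hyperplane gives $\beta\lesssim r^2$. Let $h$ be $s$-flat on a disc of radius $r$ about $x'$, with $s\le r$ and $h(x')=x_n$. By Lemma \ref{L:flat}(a), its graph over the half disc stays near $x$. The mean value inequality for $\varrho-c|z-x|^2$ on this graph gives $s\gtrsim r^2$.

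(b) Type at most $k$ means that at no point $x\in M$ is there a holomorphic $h$ with $h(x')=x_2$ and $\rho(x'+\zeta,h(x'+\zeta))=o(|\zeta|^k)$. Removing the harmonic Taylor terms one degree at a time, we obtain polynomials $h_x$ with $h_x(x')=x_2$ and
\[
\rho(x'+\zeta,h_x(x'+\zeta))=P_x(\zeta)+o(|\zeta|^k),\qquad P_x=\sum_{\substack{i,j\ge1\\i+j\le k}}a_{ij}(x)\zeta^i\bar\zeta^j .
\]
The coefficients are continuous in $x$, the error is locally uniform, and $P_x\ne0$. So the function $\Lambda(x,r)=\sum|a_{ij}(x)|r^{i+j}$ of \cite{NRSW} satisfies $\Lambda\gtrsim r^k$, and $\beta\lesssim\Lambda$.

Conversely, let $h$ be $\Lambda$-flat on $B(x',r)$ with $h(x')=x_2$. By Lemma \ref{L:flat}(b), $|h-h_x|\lesssim\Lambda$ on the half disc. Since $\varphi\in C^1$, on that disc $\rho(\cdot,h)$ is the sum of $P_x$, a harmonic function and an error $o(\Lambda)$. The distance to the harmonic functions is a norm on the span of the monomials in $P_x$. Hence $\sup|\rho(\cdot,h)|\gtrsim\Lambda$. Thus $\beta\approx\Lambda$, and \eqref{E:doub} follows.\qed
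\medskip

\noindent{\bf Remark B.} Let $n=2$ and $\varphi=\varphi(z_1)$, and suppose that $\mu=\Delta\varphi$ is a doubling measure. Testing against a bump function gives $\mu(B(x',r/2))\lesssim\beta(x,r)$. The $\mu$-measure of concentric discs decays like a power of the radius, so the Green potential of $\mu$ in $B(x',r)$ is $O(\mu(B(x',r)))$. By the Riesz decomposition, $\beta(x,r)\approx\mu(B(x',r))$, and \eqref{E:doub} holds.

\subsection{Domains over a planar base}
Let $F$ map the unit disc conformally onto $G\subset\C$, and let $R(F(w))=|F'(w)|(1-|w|^2)$ be the conformal radius. The domain
\[
D_G=\{(z',\zeta)\in\C^{n-1}\times G:\ |z'|^2<R(\zeta)\}
\]
is the image of the unit ball under $(z',w)\mapsto(z'\sqrt{F'(w)},F(w))$. So it is pseudoconvex. Over $G$ its boundary is smooth and strongly pseudoconvex.

\begin{Lem}\label{L:ex}
Suppose that near a boundary point with $|z'|\lesssim1$, a domain is given by $|z'|^2<R(\zeta)$ with $R$ Lipschitz. Suppose that $\nabla R$ stays within $\eps'$ of a fixed vector of length $2$, and that $|\nabla^2R|\le\eps'/R$ where $R>0$. If $\eps'$ is small, there is an affine chart at that point with Lipschitz constant $O(\eps')$ in which $\beta\approx\beta_*\approx r^2$. The constants depend only on $n$ and the bound for $|z'|$.
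\end{Lem}
\begin{proof}
Choose the chart as in the proof of Theorem \ref{T:main}, using the fixed vector in place of $\nabla R$. Then $|\rho|\approx\big||z'|^2-R\big|$, and graphs over $z'$ are preserved. Let $x=(x',\zeta_0)$ be a nearby boundary point and $b=|x'|$. Let $L$ be $dR(\zeta_0)$ if $b>0$, and the functional given by the fixed vector if $b=0$. The hypotheses give
\[
|R(\zeta_0+v)-R(\zeta_0)-Lv|\lesssim\eps'\min(|v|,|v|^2/b^2).
\]
Let $h_0$ be the complex affine function with $L(h_0-\zeta_0)=2\Re\sum(z_j-x_j)\bar x_j$ and $h_0(x')=\zeta_0$. Then $|h_0-\zeta_0|\lesssim br$ on $B(x',r)$. So, wherever $|h-h_0|\lesssim r^2$ in this ball,
\[
|z'|^2-R(h)=|z'-x'|^2-L(h-h_0)+O(\eps'r^2).
\]
Taking $h=h_0$ gives $\beta\lesssim r^2$. If $h$ is $r^2$-flat on a disc of radius $r$ about $x'$ and $h(x')=\zeta_0$, the formula applies on the half disc by Lemma \ref{L:flat}(b). Averaging over its boundary circle gives $\beta_*\gtrsim r^2$.
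\end{proof}

\noindent\emph{Proof of Theorem \ref{T:sharp}(a).} If $bG$ is of class $C^1$, then $\arg F'$ is continuous on the closed disc, by Lindel\"of's theorem \cite[Ch.~3]{Po}. Hence $(1-|w|^2)F''/F'\to0$ as $|w|\to1$. The formula
\[
\frac{\partial R}{\partial\zeta}=\frac{|F'|}{F'}\Big((1-|w|^2)\frac{F''}{2F'}-\bar w\Big)
\]
shows that $R$ extends to a $C^1$ function on $\C$, with $|\nabla R|=2$ on $bG$. Thus $D_G$ is of class $C^1$, and the line $z'=0$ is transversal to its boundary and meets it in $G$. Koebe's estimates give $|\nabla^3R|\lesssim R^{-2}$. With the uniform continuity of $\nabla R$, this yields $|\nabla^2R|=o(1/R)$ as $R\to0$. Lemma \ref{L:ex} now applies at the points of $\{0\}\times bG$.\qed

\subsection{Proof of Theorem \ref{T:sharp}(b)}
The obstruction is a zero of a Mellin symbol, as in Barrett's analysis of the worm \cite{Ba}. Let $\alpha>1$ be close to $1$, and let $G$ be the sector $\{\zeta=re^{i\theta}:|\theta|<\alpha\pi/2\}$. Then $R=2\alpha r\cos(\theta/\alpha)$. Let $D$ be the bounded domain obtained from $D_G$ by the map $(z',\zeta)\mapsto(z',\zeta)/(1+\zeta)$. We continue to use $(z',\zeta)$ as coordinates on $D$.

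The automorphism $(z',\zeta)\mapsto(z',1)/\zeta$ of $D_G$ induces a Euclidean isometry of $D$, so it suffices to find charts where $|\zeta|\le1$. Extend $R$ by $-2\dist(\zeta,G)$ outside $G$. Then Lemma \ref{L:ex} applies with $\eps'=O(\alpha-1)$. So $D$ is strongly pseudoconvex and is covered by $(K,O(\alpha-1))$-charts, with $K$ independent of $\alpha$.

Surface measure on $bD_G$ is a constant times $R^{n-2}(R+|R_\zeta|^2)^{1/2}\,r\,dr\,d\theta\,d\Theta$, where $d\Theta$ is the uniform measure in $z'/|z'|$. Therefore on $bD$, for $r\le1$,
\begin{gather*}
d\sigma=c\,(1+O(r^{1/2}))\,r^{n-1}A(\theta)\,dr\,d\theta\,d\Theta,\\
A(\theta)=\cos^{n-2}(\theta/\alpha)\,\big(1+(\alpha^2-1)\cos^2(\theta/\alpha)\big)^{1/2}.
\end{gather*}
Let $\widehat A(k)=\int_{-\alpha\pi/2}^{\alpha\pi/2}e^{ik\theta}A(\theta)\,d\theta$, which is real. At $\alpha=1$ we have $\widehat A(n)=0$, and the derivative of $\widehat A(n)$ with respect to $\alpha$ is
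\[
\int_{-\pi/2}^{\pi/2}\big(\cos nt\,\cos^nt-nt\sin nt\,\cos^{n-2}t\big)\,dt=\frac\pi{2^n}-\frac{n\pi}{(n-1)2^{n-1}}<0 .
\]
Here we integrated by parts, using
\[
(n-1)\sin nt\,\cos^{n-2}t=-\big(\cos((n-1)t)\,\cos^{n-1}t\big)'.
\]
Since $\widehat A(0)>0$, for $\alpha$ close to $1$ there is a $k\in(0,n)$ with $\widehat A(k)=0$. Let $p=2n/(n-k)$, so that $n/p'-n/p=k$.

The functions $u_s=(\zeta+s)^{-n/p'}$, $0<s<1/100$, belong to $A(D)$, and $\|u_s\|_{p'}^{p'}\approx\log(1/s)$. We claim that
\begin{equation}\label{E:claim}
\Big|\int_{bD}v\,\overline{u_s}\,d\sigma\Big|\le C_*\|v\|_p\qquad\text{for all }v\in\mathcal H^2\cap L^p ,
\end{equation}
uniformly in $s$. If $\mathcal S_1$ were bounded on $L^p$, we could take $v=\mathcal S_1g$ with $g\in L^p$ arbitrary. This would give $\|u_s\|_{p'}\le C_*$, which is false.

To prove \eqref{E:claim}, let $\xi=\log r$. Choose a cutoff $\phi(\xi)$ supported in $(\log s,0)$, equal to $1$ on $(1+\log s,-1)$, with bounded derivative. In the integral we may replace $\overline{u_s}\,d\sigma$ by $c\,\phi\,\overline{\zeta^{-n/p'}}\,r^{n-1}A\,dr\,d\theta\,d\Theta$. Indeed, the density of the difference with respect to $d\sigma$ has bounded $L^{p'}$ norm.

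The average of $v$ in $\Theta$ is the holomorphic function $v(0,\zeta)$. Put $f=\zeta^{n/p}v(0,\zeta)$, so that $\iint_{\xi<0}|f|^pA\,d\xi\,d\theta\le C_*\|v\|_p^p$. What remains to be estimated is $\iint f\phi\,e^{ik\theta}A\,d\xi\,d\theta$.

Since $\widehat A(k)=0$, the function $e^{ik\theta}A$ has a primitive $E(\theta)$ that vanishes at both endpoints, and $|E|\le C_*A$. Using $\partial_\theta f=i\,\partial_\xi f$, we integrate by parts twice and get
\[
\iint f\,\phi\,e^{ik\theta}A\,d\xi\,d\theta=i\iint f\,\phi'\,E\,d\xi\,d\theta .
\]
This identity holds for $v\in A(D)$, and it extends to $\mathcal H^2$ by continuity. Its right side is at most $C_*\|v\|_p$, because $\phi'$ is supported in two intervals of length $1$. This proves \eqref{E:claim}, and the theorem.\qed

\end{document}
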